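\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}
\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\hfill$\square$\end{trivlist}}
\newenvironment{definition}[1][Definition]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newenvironment{remark}[1][Remark]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\SL}{SL}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{Linear Gonality Bounds for Modular Curves in Positive Characteristic}
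\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The gonality of a curve is the least degree of a nonconstant function on it. Abramovich proved in 1996 that the gonality of a complex modular curve grows linearly with its index. Over an algebraically closed field of characteristic $p$, Poonen proved that it tends to infinity, with a bound of square root order, and linear growth has remained open. In this paper, we prove linear growth. We first show that a curve over $\F_q$ with gonality $\gamma$ over the algebraic closure has at most $(q+1)\gamma$ rational points. We then show that every modular curve of index $\mu$ in characteristic $p$, Igusa level included, has gonality at least $\frac{p-1}{12(p^2+1)}\mu$. For $p=2$ and $p=3$, infinitely many curves attain this bound. It follows that a complex modular curve whose level is not a multiple of $6$ has gonality at least $\mu/60$. This constant is optimal, and it is larger than the constant $1/96$ that Abramovich's method would give under Selberg's eigenvalue conjecture. Finally, we obtain linear bounds for the level covers of any family of abelian varieties over a curve over $\overline{\F}_p$ with a supersingular fiber.
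\end{abstract}

\begin{IEEEkeywords}
Gonality, modular curves, Igusa curves, rational points, Riemann-Roch spaces, supersingular elliptic curves
\end{IEEEkeywords}

\section{Introduction}
Lower bounds on the gonality of modular curves control the torsion of elliptic curves over function fields and the points of small degree over number fields. Let $X$ be a complex modular curve of index $\mu$. Zograf \cite{Zog} and Abramovich \cite{Abr} used the first eigenvalue $\lambda_1$ of the Laplacian to bound its gonality. Abramovich's inequality is $\gon(X)\ge\lambda_1\mu/24$. With the estimate $\lambda_1\ge 975/4096$ of Kim and Sarnak \cite{Kim}, it reads
\begin{equation}\label{eq:abr}
\gon(X)\ge \frac{325}{32768}\,\mu\approx\frac{\mu}{100.8}.
\end{equation}
Selberg's conjecture $\lambda_1\ge 1/4$ would give $\mu/96$. Ellenberg, Hall and Kowalski \cite{EHK} extended the spectral method to other families of covers in characteristic zero. Cornelissen, Kato and Kool \cite{CKK} gave a graph-theoretic version for Drinfeld modular curves of generic characteristic.

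For modular curves in characteristic $p$, the usual tool is Ogg's count of supersingular points \cite{Ogg}. The same points give the long algebraic geometry codes of Ihara \cite{Iha} and of Tsfasman, Vl\u adu\c t and Zink \cite{TVZ}. They yield a linear bound on the degree of functions \emph{defined over $\F_{p^2}$}. However, the gonality may drop when the constant field is enlarged; see \cite{FGH} for examples. Poonen \cite{Poo} used the Castelnuovo-Severi inequality to show that, for a curve with a rational point, it drops at most to its square root. He deduced that the gonality of modular curves over $\overline{\F}_p$ tends to infinity, with a bound of order $\sqrt{\mu}$ for levels prime to $p$. Related results are due to Schweizer \cite{Sch} for Drinfeld modular curves, and to Cadoret and Tamagawa \cite{CT} for covers arising from Galois representations. To our knowledge, the analogue of Abramovich's linear bound over $\overline{\F}_p$ has remained open.

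In this paper, we prove this analogue. Our method resembles a step in the construction of complementary dual codes by Mesnager, Tang and Qi \cite{MTQ}. They consider functions $f\in\mathcal L(G)$ and $f'\in\mathcal L(H)$ which agree on a divisor $D$ of rational points, and observe that
\begin{equation}\label{eq:dich}
\text{either}\quad f=f'\in\mathcal L(\gcd(G,H))\qquad\text{or}\qquad 0\ne f-f'\in\mathcal L(\lcm(G,H)-D).
\end{equation}
They choose $G$ and $H$ so that both spaces vanish, and conclude that two codes meet trivially. In our argument, (\ref{eq:dich}) works in the other direction. A function $f$ over the algebraic closure and its pullback by Frobenius always agree at the rational points. The first alternative is impossible, so the second one bounds $\deg D$. The argument is elementary, and it does not require $f$ to be defined over the ground field.

We first obtain a general bound for the fixed points of an endomorphism (Theorem \ref{thm:fix}). Then, with
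\[
c_p=\frac{p-1}{12(p^2+1)},
\]
we prove that $\gon(X)\ge c_p\,\mu$ for every modular curve $X$ of index $\mu$ over an algebraically closed field of characteristic $p$ (Theorem \ref{thm:main}). The same bound holds over $\mathbb C$ when $p$ does not divide the level (Theorem \ref{thm:complex}). It improves (\ref{eq:abr}) for every level which is not a multiple of $210$, and it determines the exact gonality of infinitely many curves $X(N)$ (Corollary \ref{cor:exact}). Finally, we treat general covers (Theorem \ref{thm:cover}).

The rest of the paper is arranged as follows. Section \ref{sec:prel} collects the facts that we need on divisors, gonality and modular curves. Section \ref{sec:gen} contains the general bound. Section \ref{sec:mod} applies it to modular curves, and Section \ref{sec:cov} applies it to other covers.

\section{Preliminaries}\label{sec:prel}
This section fixes the notation and states the known results used below.

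\subsection{Divisors and gonality}
Unless stated otherwise, a curve is smooth, projective and connected over an algebraically closed field $k$. For a curve $X$, we use the following notation.
\begin{itemize}
\item $k(X)$ is the function field of $X$, and $v_P$ is the valuation at a point $P$;
\item $(f)_\infty$ is the pole divisor of $f\in k(X)$, and $\deg f=\deg (f)_\infty$;
\item $\mathcal L(G)=\{f\in k(X)^*:(f)+G\ge 0\}\cup\{0\}$, which is zero if $\deg G<0$;
\item $\gcd(G,H)$ and $\lcm(G,H)$ are the coefficientwise minimum and maximum of $G$ and $H$;
\item $\gon(X)$ is the least degree of a nonconstant $f\in k(X)$.
\end{itemize}
The letter $\varphi$ denotes Euler's function, and $\ell$ always denotes a prime. For a geometrically connected curve $X$ over $\F_q$, we write $\overline X$ for its base change to $\overline{\F}_q$. The $q$-power Frobenius endomorphism of $\overline X$ has degree $q$, and its fixed points are the points of $X(\F_q)$.

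\begin{lemma}\label{lem:gon}
The gonality has the following properties.

{\rm (1)} If $\pi:Y\to X$ is nonconstant, then $\gon(X)\le\gon(Y)\le\deg\pi\cdot\gon(X)$.

{\rm (2)} A curve of genus $g$ has gonality at most $(g+3)/2$.

{\rm (3)} The gonality is unchanged by an extension of algebraically closed fields.

{\rm (4)} For a smooth projective family of curves over a discrete valuation ring, the gonality of the geometric special fiber is at most that of the geometric generic fiber.
\end{lemma}
For (1)--(3), see \cite[Appendix]{Poo}. For (4), extend the ring so that a line bundle of minimal degree with two independent sections is defined on the generic fiber. It extends over the family, and $h^0$ is upper semicontinuous.

\begin{definition}
Let $\theta:X\to X$ be a nonconstant morphism other than the identity. For a fixed point $P$ with local parameter $t$, put $i_P(\theta)=v_P(t\circ\theta-t)$. The \emph{fixed divisor} of $\theta$ is
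\[
\Fix(\theta)=\sum_{\theta(P)=P} i_P(\theta)\,P .
\]
\end{definition}
Each $i_P(\theta)$ is a positive integer independent of $t$. If $\tau$ is an automorphism of prime order $p$, then Hilbert's different formula \cite[Section 3.8]{Sti} shows that the different of $X\to X/\langle\tau\rangle$ is
\begin{equation}\label{eq:diff}
(p-1)\Fix(\tau).
\end{equation}

\subsection{Modular curves}
Let $N\ge3$ be invertible in $k$, and fix a primitive $N$-th root of unity $\zeta\in k$. The curve $X(N)$ is the compactification of the fine moduli scheme of triples $(E,P,Q)$, where $E$ is an elliptic curve and $(P,Q)$ is a basis of $E[N]$ with Weil pairing $e_N(P,Q)=\zeta$. It has a smooth projective model over $\Z[\zeta,1/N]$ with geometrically connected fibers \cite[Chapter 10]{KM}. Its degree over the $j$-line and its genus are
\begin{equation}\label{eq:index}
\mu_N=\frac12\,\#\SL_2(\Z/N\Z)=\frac{N^3}{2}\prod_{\ell\mid N}(1-\ell^{-2}),\qquad g=1+\frac{\mu_N(N-6)}{12N}.
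\end{equation}

Now let $k$ have characteristic $p$. The Eichler-Deuring formula \cite[Section 12.4]{KM} states that $\sum_E 1/\#\mathrm{Aut}(E)=(p-1)/24$, where $E$ runs over the supersingular curves. The group $\mathrm{Aut}(E)$ acts freely on the $2\mu_N$ bases of $E[N]$ with pairing $\zeta$. Hence the number of supersingular points of $X(N)$ is
\begin{equation}\label{eq:ss}
s_N=\frac{(p-1)\mu_N}{12}.
\end{equation}

An \emph{Igusa structure} of level $p^e$ on $E$ is a generator of the kernel of the Verschiebung $E^{(p^e)}\to E$. Adding it to the moduli problem gives a curve $X(p^e;N)$, with $X(1;N)=X(N)$. The following facts go back to Igusa; see \cite[Sections 12.6, 12.7 and 12.9]{KM}.

\begin{theorem}\label{thm:igusa}
Let $e\ge1$. The curve $X(p^e;N)$ is connected, and $X(p^e;N)\to X(N)$ is Galois with group $(\Z/p^e\Z)^*$. This cover is totally ramified at the supersingular points and unramified at all other points, including the cusps. If $X(p^e;N)$ has genus $g_e$ and $n_e$ cusps, then
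\[
2g_e-2+n_e=\frac{p^e\varphi(p^e)\,\mu_N}{12}.
\]
\end{theorem}

The curve $X(p^e;N)$ is Galois over the $j$-line with group $\big((\Z/p^e\Z)^*\times\SL_2(\Z/N\Z)\big)/\{\pm1\}$. As in \cite{Poo}, a \emph{modular curve} over $k$ is a quotient of some $X(p^e;N)$ by a subgroup of this group. Levels $N\le 2$ are included, since they give quotients of curves of higher level. A complex modular curve of level $N$ is a curve $X_\Gamma$ with $\Gamma(N)\subseteq\Gamma\subseteq\SL_2(\Z)$. In both cases, the \emph{index} $\mu(X)$ is the degree of $X$ over the $j$-line.

\section{A general bound from fixed points}\label{sec:gen}
In this section, we bound the fixed divisor of an endomorphism in terms of the degree of a single function. We begin with a local statement.

\begin{proposition}\label{prop:local}
If $\theta(P)=P$ and $f\in k(X)$ is regular at $P$, then $v_P(f\circ\theta-f)\ge i_P(\theta)$.
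\end{proposition}
\begin{proof}
Let $t$ be a local parameter at $P$, and put $u=t\circ\theta$, so that $v_P(u)\ge1$. Write $f=\sum_{j\ge0}a_jt^j$ with $a_j\in k$. Then $f\circ\theta-f=\sum_{j\ge1}a_j(u^j-t^j)$, which is divisible by $u-t$ in $k[[t]]$.
\end{proof}

\begin{theorem}\label{thm:fix}
Let $X$ be a curve, let $\theta:X\to X$ be a nonconstant morphism other than the identity, and let $f\in k(X)$ be nonconstant. Then one of the following holds:

{\rm (1)} $\theta$ is an automorphism and $f\circ\theta=f$;

{\rm (2)} $\deg\Fix(\theta)\le(\deg\theta+1)\deg f$.
\end{theorem}
\begin{proof}
Put $D=\Fix(\theta)$. Since $k$ is infinite, there is an $a\in k$ which is not a value of $f$ on $\Supp D$. Replacing $f$ by $1/(f-a)$ changes neither (1) nor (2). So we may assume that $f$ has no pole in $\Supp D$. Put
\[
G=(f)_\infty,\qquad H=(f\circ\theta)_\infty=\theta^*G.
\]
Then $\deg H=\deg\theta\cdot\deg f$. As $\theta$ fixes every point of $\Supp D$, both $G$ and $H$ have support disjoint from $D$. We have $f\in\mathcal L(G)$ and $f\circ\theta\in\mathcal L(H)$. Let $h=f\circ\theta-f$, and follow the two alternatives of (\ref{eq:dich}).

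Suppose that $h=0$. Then $G=H=\gcd(G,H)$. Comparing degrees gives $\deg\theta=1$, so (1) holds.

Suppose that $h\ne0$. Its poles are bounded by $\lcm(G,H)$, and it vanishes along $D$ by Proposition \ref{prop:local}. Thus $\mathcal L(\lcm(G,H)-D)\neq\{0\}$, and
\[
\deg D\le\deg\lcm(G,H)\le\deg G+\deg H=(\deg\theta+1)\deg f.
\]
So (2) holds.
\end{proof}

Two corollaries follow at once.

\begin{corollary}\label{cor:endo}
If $\theta:X\to X$ has degree $q\ge2$ and at least $s$ fixed points, then $\gon(X)\ge s/(q+1)$.
\end{corollary}

\begin{corollary}\label{cor:points}
Every smooth, projective, geometrically connected curve $X$ over $\F_q$ satisfies
\[
\#X(\F_q)\le(q+1)\gon(\overline X).
\]
\end{corollary}

\begin{remark}
For automorphisms of Riemann surfaces, Theorem \ref{thm:fix} is classical \cite[Section V.1]{FK}. Treating Frobenius as an endomorphism over $\overline{\F}_q$, and twisting it by automorphisms, are familiar from Bombieri's proof of the Weil bound \cite{Bom}. Corollary \ref{cor:points} is also well known when $\gon(\overline X)$ is replaced by the gonality over $\F_q$: a function defined over $\F_q$ sends $X(\F_q)$ into $\mathbb P^1(\F_q)$. That proof does not apply to a function defined over a larger field, and this is where the square root is lost in \cite{Poo}.
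\end{remark}

\begin{example}
Let $q$ be a square, and let $X_i$ be curves over $\F_q$ of genus $g_i\to\infty$ with $\#X_i(\F_q)/g_i\to\sqrt q-1$, as in \cite{Iha} and \cite{TVZ}. Then $\liminf\gon(\overline X_i)/g_i\ge(\sqrt q-1)/(q+1)$. In the same way, the geometric gonality is linear in the genus in every asymptotically good family.
\end{example}

\section{Explicit bounds for modular curves}\label{sec:mod}
To use Theorem \ref{thm:fix}, we need endomorphisms of small degree with many fixed points. For levels prime to $p$, we use a twist of Frobenius. For Igusa levels, we use ramified automorphisms.

\subsection{Levels prime to the characteristic}
In this subsection and the next, $k$ is algebraically closed of characteristic $p$, and $N\ge3$ is prime to $p$. The endomorphism in the following lemma underlies the point counts of \cite{Iha}, \cite{Ogg} and \cite{Poo}.

\begin{lemma}\label{lem:theta}
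The curve $X(N)$ has an endomorphism of degree $p^2$ which fixes every supersingular point.
\end{lemma}
\begin{proof}
Choose an integer $u$ with $up\equiv1\pmod N$. For an elliptic curve $E$ over a $k$-scheme, let $F:E\to E^{(p^2)}$ be the relative Frobenius isogeny of degree $p^2$. Put
\[
\theta(E,P,Q)=\big(E^{(p^2)},\,uF(P),\,uF(Q)\big).
\]
Since $e_N(uF(P),uF(Q))=e_N(P,Q)^{u^2p^2}=\zeta$, this is again a point of the moduli problem. The construction commutes with base change. So it defines a $k$-morphism of the moduli scheme to itself. It satisfies $j\circ\theta=j^{p^2}$, and therefore extends to an endomorphism of $X(N)$ of degree $p^2$.

Let $E/k$ be supersingular. Then $[p]$ is purely inseparable of degree $p^2$. Hence $[p]=\alpha\circ F$ for an isomorphism $\alpha:E^{(p^2)}\to E$. We get $\alpha(uF(P))=upP=P$ and $\alpha(uF(Q))=Q$. Thus $\theta$ fixes the point $(E,P,Q)$.
\end{proof}

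\begin{proposition}\label{prop:XN}
Over $k$, we have $\gon(X(N))\ge c_p\,\mu_N$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:theta} and Corollary \ref{cor:endo}, the gonality is at least $s_N/(p^2+1)$. This equals $c_p\mu_N$ by (\ref{eq:ss}).
\end{proof}

\subsection{Igusa levels}
The number of supersingular points does not grow in the Igusa tower, so Proposition \ref{prop:XN} does not extend directly. As in \cite{Poo}, we use the large ramification of the tower. It forces a function of small degree to come from the level below.

\begin{proposition}\label{prop:igusa}
For every $e\ge0$,
\[
\gon(X(p^e;N))\ge\varphi(p^e)\cdot\min\Big\{\gon(X(N)),\,\frac{\mu_N}{24}\Big\}.
\]
\end{proposition}
\begin{proof}
Write $Y_e=X(p^e;N)$, and let $m$ be the minimum in the statement. We use induction on $e$, the case $e=0$ being clear. Let $e\ge1$, and let $f\in k(Y_e)$ have degree $\gon(Y_e)$.

First let $e=1$. If $f$ is invariant under the Galois group of $Y_1\to Y_0$, then it comes from $Y_0$, and $\deg f\ge(p-1)\gon(Y_0)\ge(p-1)m$. Otherwise $f\circ\tau\ne f$ for some $\tau$ in this group. By Theorem \ref{thm:igusa}, $\tau$ fixes the $s_N$ supersingular points of $Y_1$. Theorem \ref{thm:fix} gives
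\[
\deg f\ge\frac{s_N}{2}=\frac{(p-1)\mu_N}{24}\ge(p-1)m.
\]

Now let $e\ge2$. The cover $Y_e\to Y_{e-1}$ is cyclic of degree $p$. Let $\tau$ generate its group. If $f\circ\tau=f$, then $f$ comes from $Y_{e-1}$, and by induction
\[
\deg f\ge p\gon(Y_{e-1})\ge p\,\varphi(p^{e-1})\,m=\varphi(p^e)\,m.
\]
Suppose that $f\circ\tau\ne f$. The cover is unramified at the cusps, so $n_e=p\,n_{e-1}$. By the Hurwitz formula and Theorem \ref{thm:igusa}, its different has degree
\[
(2g_e-2+n_e)-p\,(2g_{e-1}-2+n_{e-1})=\frac{(p^e-p^{e-1})\,\varphi(p^e)\,\mu_N}{12}.
\]
By (\ref{eq:diff}), $\deg\Fix(\tau)=p^{e-1}\varphi(p^e)\mu_N/12$. Theorem \ref{thm:fix} now gives $\deg f\ge p^{e-1}\varphi(p^e)\mu_N/24\ge\varphi(p^e)\,m$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Every modular curve $X$ over an algebraically closed field of characteristic $p$ satisfies
\[
\frac{p-1}{12(p^2+1)}\,\mu(X)\le\gon(X)\le\mu(X).
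\]
\end{theorem}
\begin{proof}
The function $j$ gives the upper bound. Let $X$ be a quotient of $Y=X(p^e;N)$. We have $c_p\le1/60<1/24$ for every prime $p$. So Propositions \ref{prop:XN} and \ref{prop:igusa} give
\[
\gon(Y)\ge c_p\,\varphi(p^e)\mu_N=c_p\,\mu(Y).
\]
The map $Y\to X$ has degree $\mu(Y)/\mu(X)$. By Lemma \ref{lem:gon}(1), $\gon(X)\ge\gon(Y)\mu(X)/\mu(Y)\ge c_p\,\mu(X)$.
\end{proof}

\begin{corollary}\label{cor:igusa}
If $N\ge5$, then $\gon(X(p^e;N))=\varphi(p^e)\gon(X(N))$ for every $e\ge0$.
\end{corollary}
\begin{proof}
We have $\mu_5=60$, and $\mu_N>3N^3/\pi^2>8N$ for $N\ge6$. So $\mu_N\ge8N$ in all cases. By (\ref{eq:index}) and Lemma \ref{lem:gon}(2),
\[
\gon(X(N))\le\frac{\mu_N}{24}+2-\frac{\mu_N}{4N}\le\frac{\mu_N}{24}.
\]
Proposition \ref{prop:igusa} gives one inequality, and Lemma \ref{lem:gon}(1) gives the other.
\end{proof}

\begin{example}
Let $p=2$ or $p=3$, so that $c_p=1/60$. The curve $X(5)$ has genus $0$ and index $60$. Hence $X(p^e;5)$ has index $60\varphi(p^e)$ and gonality $\varphi(p^e)$. The lower bound of Theorem \ref{thm:main} is attained for every $e$.
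\end{example}

The main result also bounds the torsion of elliptic curves over function fields.

\begin{corollary}\label{cor:torsion}
Let $C$ be a curve over $k$, and let $E$ be an elliptic curve over $k(C)$ with nonconstant $j$-invariant. If $E(k(C))$ has a point of order $p^eM$ with $p\nmid M$, then
\[
\varphi(p^e)\,M^2\le\frac{4\pi^2(p^2+1)}{p-1}\,\gon(C).
\]
\end{corollary}
\begin{proof}
The curve $E$ has rational points of orders $M$ and $p^e$. The image of the second one in $E^{(p^e)}$ under Frobenius is an Igusa structure of level $p^e$. We obtain a nonconstant map from $C$ to the modular curve $X$ which classifies a point of order $M$ together with an Igusa structure of level $p^e$. Counting these data up to sign gives
\[
\mu(X)\ge\frac12\,\varphi(p^e)M^2\prod_{\ell\mid M}(1-\ell^{-2})\ge\frac{3}{\pi^2}\,\varphi(p^e)M^2.
\]
Finally, $\gon(C)\ge\gon(X)\ge c_p\mu(X)$ by Lemma \ref{lem:gon}(1) and Theorem \ref{thm:main}.
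\end{proof}

\subsection{Complex modular curves}
Since the bound holds over $\overline{\F}_p$, it lifts to a bound over $\mathbb C$.

\begin{theorem}\label{thm:complex}
Let $X$ be a complex modular curve of level $N$, and let $p$ be a prime which does not divide $N$. Then $\gon(X)\ge c_p\,\mu(X)$. In particular,
\[
\gon(X)\ge
\begin{cases}
\mu(X)/60 & \text{if } 6\nmid N,\\
\mu(X)/78 & \text{if } 5\nmid N,\\
\mu(X)/100 & \text{if } 7\nmid N.
\end{cases}
\]
\end{theorem}
\begin{proof}
Replacing $N$ by a multiple prime to $p$, we may assume that $N\ge3$. The curve $X(N)$ has good reduction at the primes above $p$. By Lemma \ref{lem:gon}(3), Lemma \ref{lem:gon}(4) and Proposition \ref{prop:XN}, its gonality over $\mathbb C$ is at least $c_p\mu_N$. The map $X(N)\to X$ has degree $\mu_N/\mu(X)$, so Lemma \ref{lem:gon}(1) gives the first claim. For the second, note that $c_2=c_3=1/60$, $c_5=1/78$ and $c_7=1/100$.
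\end{proof}

All three constants are larger than the one in (\ref{eq:abr}), and the first two are larger than $1/96$. The first one is optimal, as the next corollary shows.

\begin{corollary}\label{cor:exact}
Let $X_\Gamma$ be a complex modular curve whose level is not a multiple of $6$, and suppose that $\Gamma\subseteq\pm\Gamma(5)$. Then $\gon(X_\Gamma)=\mu(X_\Gamma)/60$. In particular, if $5\mid N$ and $6\nmid N$, then
\[
\gon(X(N))=\frac{N^3}{120}\prod_{\ell\mid N}(1-\ell^{-2}).
\]
\end{corollary}
\begin{proof}
The map $X_\Gamma\to X(5)\cong\mathbb P^1$ has degree $\mu(X_\Gamma)/60$. Theorem \ref{thm:complex} shows that no function has smaller degree.
\end{proof}

\begin{example}
Table \ref{tab:XN} compares the two lower bounds for some curves $X(N)$. In each row, the new bound is the exact gonality. For $N=7,8,9$, this follows from Lemma \ref{lem:gon}(2). For the other rows, it follows from Corollary \ref{cor:exact}.
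\end{example}

\begin{table}[htbp]
\centering
\caption{Lower bounds for the gonality of $X(N)$ over $\mathbb C$}\label{tab:XN}
\begin{tabular}{|c|c|c|c|c|}
\hline
$N$ & Index & Genus & Bound (\ref{eq:abr}) & Theorem \ref{thm:complex}\\ \hline
7 & 168 & 3 & 2 & 3\\
8 & 192 & 5 & 2 & 4\\
9 & 324 & 10 & 4 & 6\\
10 & 360 & 13 & 4 & 6\\
15 & 1440 & 73 & 15 & 24\\
20 & 2880 & 169 & 29 & 48\\
25 & 7500 & 476 & 75 & 125\\ \hline
\end{tabular}
\end{table}

\section{Linear bounds for general covers}\label{sec:cov}
In this section, we give a criterion for linear growth which does not depend on a moduli interpretation. It only requires a rational point at which Frobenius is central.

Let $U$ be a smooth geometrically connected curve over $\F_q$, not necessarily projective. Let $\Gamma$ be a finite group, and let $T\to U$ be a right $\Gamma$-torsor over $\F_q$. Denote by $F$ the $q$-power Frobenius endomorphism of $\overline T$. We say that $x\in U(\F_q)$ has \emph{Frobenius element} $z\in\Gamma$ if $F(y)=yz$ for some geometric point $y$ above $x$. The gonality of an open curve means that of its smooth projective model.

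\begin{theorem}\label{thm:cover}
Let $z$ be a central element of $\Gamma$, and suppose that $s\ge1$ points of $U(\F_q)$ have Frobenius element $z$. Let $Y\to\overline U$ be a connected cover dominated by a connected component of $\overline T$. Then
\[
\gon(Y)\ge\frac{s}{q+1}\,\deg(Y/\overline U).
\]
\end{theorem}
\begin{proof}
Define an endomorphism of $\overline T$ by $\theta(y)=F(y)z^{-1}$. The map $F$ commutes with $\Gamma$. So if $F(y)=yz$, then $F(y\sigma)=yz\sigma=(y\sigma)z$ for every $\sigma\in\Gamma$. Hence $\theta$ fixes every geometric point above the $s$ given points.

Let $T_0$ be a component of $\overline T$ which dominates $Y$. It surjects onto $\overline U$, so it contains a fixed point of $\theta$. Thus $\theta(T_0)\subseteq T_0$. The restriction of $\theta$ to $T_0$ lifts the Frobenius endomorphism of $\overline U$, so it has degree $q$. It extends to the smooth projective model of $T_0$, where it has at least $s\deg(T_0/\overline U)$ fixed points. Corollary \ref{cor:endo} gives
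\[
\gon(T_0)\ge\frac{s}{q+1}\deg(T_0/\overline U).
\]
Now apply Lemma \ref{lem:gon}(1) to $T_0\to Y$.
\end{proof}

\begin{corollary}
If $U(\F_q)\neq\emptyset$, then every geometrically connected abelian \'etale cover of $U$ of degree $n$ has geometric gonality at least $n/(q+1)$.
\end{corollary}
\begin{proof}
Every element of an abelian group is central, so Theorem \ref{thm:cover} applies with $s=1$.
\end{proof}

\begin{corollary}\label{cor:abelian}
Let $A$ be an abelian scheme over a smooth connected curve $B$ over $\overline{\F}_p$, with at least one supersingular fiber. There is a constant $c>0$ with the following property. For every $N$ prime to $p$, every connected cover $Y\to B$ dominated by a component of the scheme of bases of $A[N]$ satisfies
\[
c\,\deg(Y/B)\le\gon(Y)\le\gon(B)\deg(Y/B).
\]
In particular, this holds for every connected component $Y$ of $A[N]$.
\end{corollary}
\begin{proof}
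Let $n$ be the relative dimension of $A$, and let $A_x$ be a supersingular fiber. Choose a finite field $\F_q$ over which $B$, $A$ and $x$ are defined. The Frobenius endomorphism of $A_x$ is semisimple, and its eigenvalues are $\sqrt q$ times roots of unity. After enlarging $q$, we may therefore assume that it is multiplication by the integer $\sqrt q$. This choice of $q$ does not depend on $N$.

The scheme of bases of $A[N]$ is a torsor under $\mathrm{GL}_{2n}(\Z/N\Z)$. The point $x$ has Frobenius element $\sqrt q\cdot I$, which is central. Theorem \ref{thm:cover} gives the lower bound with $c=1/(q+1)$. The upper bound is Lemma \ref{lem:gon}(1).
\end{proof}

\section{Conclusion}
We have shown that the rational points of a curve over a finite field bound its gonality over the algebraic closure, with no loss. As a result, the gonality of modular curves in characteristic $p$ is linear in the index, with a constant which is optimal for $p=2$ and $p=3$. Over $\mathbb C$, we obtained the optimal constant $1/60$ for levels which are not multiples of $6$, and the exact gonality of infinitely many curves $X(N)$. Two questions remain open. Our constant $c_p$ has order $1/p$, and we do not know whether it can be replaced by an absolute constant. We also do not know whether the bound $\mu/60$ holds over $\mathbb C$ for all levels. For multiples of $210$, our method does not improve (\ref{eq:abr}).

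\end{document}
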